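# Absolute integral closures are almost Cohen–Macaulay in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the absolute integral closure $R^+$ of an excellent domain is almost Cohen–Macaulay. The main new case is equal characteristic zero, where this answers a question of Roberts, Singh and Srinivas. We deduce colon capturing for dagger closure, a construction of big Cohen–Macaulay algebras without reduction modulo $p$, and a positive answer to a question of Bhatt, Iyengar and Ma on detecting regularity with $R^+$. We also show that every finite sequence in an absolutely integrally closed domain is almost weakly proregular. The main tool is an almost vanishing theorem for nef line bundles on finite covers, valid over any noetherian base.

## 1. Introduction

A sequence $\mathbf x=x_1,\dots,x_r$ in a ring $A$ is *weakly proregular* if the inverse systems of Koszul homology modules $H_i(x_1^k,\dots,x_r^k;A)$ are pro-zero for $i>0$. Yekutieli [Ye] explains how this condition replaces the noetherian hypothesis in the theory of derived completion and adic flatness, and verifies it for bounded prisms. We study Koszul homology for another basic non-noetherian ring: the integral closure $R^+$ of a domain $R$ in an algebraic closure of its fraction field.

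### Previous results

Let $R$ be an excellent local domain. In characteristic $p$, Hochster and Huneke [HH2] proved that $R^+$ is Cohen–Macaulay. In mixed characteristic, following Heitmann's almost version in dimension three [He], Bhatt [Bh] proved that $R^+/p^n$ is Cohen–Macaulay. Bhatt, Iyengar and Ma [BIM, §4] used weak proregularity of parameters on $R^+$ to obtain criteria for regularity.

In equal characteristic zero, the trace map prevents $R^+$ from being Cohen–Macaulay in dimension at least three. Let $v$ be a real valuation that is nonnegative on $R^+$. An element of an $R^+$-module is *$v$-almost zero* if it is killed by elements of arbitrarily small value. Roberts, Singh and Srinivas asked the following.

* For $R$ complete and $i<\dim R$, is the image of $H^i_{\mathfrak m}(R)\to H^i_{\mathfrak m}(R^+)$ almost zero [RSS, Question 1.5]?
* Do the graded analogues hold [RSS, Questions 3.2 and 3.3]?
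* Does the dagger closure of Hochster and Huneke [HH1] capture colons [RSS, Question 4.1]?

To my knowledge, the best previous results in characteristic zero concern special graded situations. They cover classes in $H^1(\operatorname{Proj}R,\mathcal O)$ [RSS, Theorem 3.4], graded rings of dimension two [RSS, Corollary 3.5], [BS], and certain section rings of abelian varieties [St]. The first question was open in dimension three.

Bhatt, Iyengar and Ma [BIM, end of §4] asked whether, in equal characteristic zero, the vanishing of $\operatorname{Tor}_i^R(k,R^+)$ for one $i\ge1$ forces $R$ to be regular. Special cases, including toric rings, are proved in [Pa] and [AP].

We answer all these questions affirmatively.

### New results

Let $A$ be a domain and $0\ne f\in A$. Call an element $\eta$ of an $A$-module **$f$-null** if
$$f\in\overline{\operatorname{Ann}(\eta)^n}\quad\text{for all }n\ge1,$$
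where the bar denotes integral closure. Such an element is $v$-almost zero for *every* real valuation $v$ nonnegative on $A$, because its annihilator contains an element of value at most $v(f)/n$. A module is called $f$-null, or $v$-almost zero, if all its elements are.

**Theorem 1.** *Let $R$ be an excellent domain and $I=(x_1,\dots,x_r)$ an ideal of height at least $h$. For $i<h$, each element of $H^i_I(R^+)$, and each element of the Koszul cohomology $H^i(\mathbf x;R^+)$, is $f$-null for some $0\neq f\in R$.*

If $I$ has height $r$, this applies to $H_1(\mathbf x;R^+)$ and hence to its quotient
$$\big((x_1,\dots,x_{r-1})R^+:x_r\big)\big/(x_1,\dots,x_{r-1})R^+ .\tag{1}$$
Thus $R^+$ is almost Cohen–Macaulay in the sense of [RSS].

The main ingredient is the following theorem, which has no hypothesis on the characteristic.

**Theorem 2.** *Let $Y$ be an integral scheme, projective over a noetherian ring. Let $H$ be an ample line bundle, and let $N$ be a line bundle with $N^k\otimes H$ ample for all $k\ge0$. Let $\alpha\in H^i(Y,N)$ with $i>0$, and let $n\ge1$. Then there are a finite surjection $\pi:Y'\to Y$ with $Y'$ integral, a line bundle $M$ with $M^n\cong\pi^*H$, and sections $c_1,\dots,c_l$ generating $M$, such that*
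$$c_j\cdot\pi^*\alpha=0\ \text{ in }H^i(Y',\pi^*N\otimes M)\quad\text{for all }j.$$

For instance, $N$ may be trivial, semiample, or nef on a projective variety.

**Theorem 3.** *Let $A$ be a normal domain with algebraically closed fraction field. Let $I=(x_1,\dots,x_r)$ and $0\ne f\in I$.*

1. *For $i>0$ and $k\ge r$, the image of $H_i(\mathbf x^k;A)\to H_i(\mathbf x;A)$ is $f$-null.*
2. *The image of $\overline{I^r}$ in $A/I$ is $f$-null.*

Applied to the powers of $\mathbf x$, part 1 says that every sequence is almost weakly proregular, with a bound depending only on its length. Weak proregularity itself fails in $\mathbb C[x,y,z]^+$ (Example 5.3).

In the next two theorems, $v$ is a real valuation that is nonnegative on $R^+$ and positive on $\mathfrak m$. Such valuations always exist.

**Theorem 4.** *Let $(R,\mathfrak m,k)$ be an excellent local domain. Let $B$ be the localization of $\prod_{\mathbb N}R^+$ at the sequences $(c_n)$ of nonzero elements with $v(c_n)\to0$.*

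1. *$B$ is a balanced big Cohen–Macaulay $R$-algebra, and every finite sequence in $B$ is weakly proregular.*
2. *$R$ is regular if and only if $\operatorname{Tor}_i^R(k,R^+)$ is $v$-almost zero for all $i\gg0$.*
3. *If $\mathbb Q\subset R$ and $\operatorname{Tor}_i^R(k,R^+)=0$ for one $i\ge1$, then $R$ is regular.*

For $\mathbb Q\subset R$, the proof of part 1 uses no reduction modulo $p$.

The *dagger closure* $I^\dagger$ of an ideal $I$ consists of the $z\in R$ whose image in $R^+/IR^+$ is $v$-almost zero.

**Theorem 5.** *Let $R\supset\mathbb Q$ be a complete local domain with system of parameters $\mathbf x=x_1,\dots,x_d$.*

1. *$(x_1,\dots,x_{i-1}):x_i\subset(x_1,\dots,x_{i-1})^\dagger$ for all $i$. Also $\overline{I^r}\subset I^\dagger$ for every ideal $I$ with $r$ generators.*
2. *For a resolution $Y\to\operatorname{Spec}R$,*
$$(\mathbf x)^\dagger=\ker\big(R\to H_0(\mathbf x;R\Gamma(Y,\mathcal O_Y))\big).$$
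*In particular, $(\mathbf x)^\dagger$ does not depend on $v$.*
3. *$R$ has rational singularities if and only if $(\mathbf x)^\dagger=(\mathbf x)$ for every system of parameters.*

The kernel in part 2 is the Koszul–Hironaka closure of [EMRS].

Finally, for a graded domain $R$, let $R^{+\mathrm{GR}}\subset R^+$ be the $\mathbb Q_{\ge0}$-graded absolute integral closure, as in [RSS, §3].

**Theorem 6.** *Let $R$ be an $\mathbb N$-graded domain of dimension $d\ge2$, finitely generated over a field $R_0$ of characteristic zero. Let $\eta$ lie in $H^i_{\mathfrak m}(R)$ with $i<d$, or in $[H^d_{\mathfrak m}(R)]_{\ge0}$. Then the image of $\eta$ in the local cohomology of $R^{+\mathrm{GR}}$ is killed by nonzero homogeneous elements of arbitrarily small degree.*

### Method

A class in $H^1(Y,N)$ defines a $\mathbb P^1$-bundle over $Y$. Almost killing the class amounts to finding a multisection that meets the section at infinity very little. We construct such a multisection explicitly when the class is zero. It is an ample divisor, so a multiple of it deforms to the bundle of any given class.

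An induction over Laurent coverings, modelled on Tate's proof of his acyclicity theorem, then passes from $H^1$ to all $H^i$. It follows that $R^+$ almost computes the cohomology of the absolute integral closure of any blow-up. We combine this with Roberts's observation [Ro] that the cohomology of a resolution is a Cohen–Macaulay complex.

### Results used

* **Openness of ampleness** [EGA, 4.7.1]. For a proper morphism of noetherian schemes, a line bundle that is ample on one fibre is relatively ample over a neighbourhood of that point.
* **Resolution** (Hironaka; [Te]). An integral excellent noetherian $\mathbb Q$-scheme has a resolution by a blow-up. The preimage of a given proper closed subset can be made a simple normal crossings divisor.
* **Vanishing** [Mu, Theorem B(i)]. Let $S\supset\mathbb Q$ be a complete local domain, $Y\to\operatorname{Spec}S$ a projective resolution, and $L$ a globally generated line bundle. Then $H^j(Y,\omega_Y\otimes L)=0$ for $j>0$.

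We also use standard duality theory, two forms of Izumi's inequality in §8, and Kawamata–Viehweg vanishing in §9. The theorems of [HH2] and [Bh] are used only for rings not containing $\mathbb Q$.

## 2. Divisors on $Y^+$

Let $Y$ be integral and projective over a noetherian ring $R$. Let $X=Y^+$ be its normalization in an algebraic closure $\bar K$ of its function field.

A *cover* is the relative spectrum of a coherent $\mathcal O_Y$-subalgebra of $\mathcal O_X$. Any integral scheme that is finite and surjective over $Y$ becomes a cover once its function field is embedded in $\bar K$. The scheme $X$ is quasi-compact and separated, and it is the filtered limit of the covers. So Cartier divisors, sections, cohomology classes, and finitely many relations among them, all descend to some cover.

A *divisor* on $X$ means a Cartier divisor $D$, and we regard $\mathcal O(D)$ as a subsheaf of $\bar K$. The sheaf $\bar K^\times/\mathcal O_X^\times$ is uniquely divisible, so divisors form a $\mathbb Q$-vector space. Call $D$:

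* *free* if $\mathcal O(D)$ is globally generated;
* *ample* if it comes from an ample divisor on a cover;
* *nef* if $D+H$ is ample for every ample $H$.

If sections $c_j$ generate $\mathcal O(D)$, their $n$-th roots generate $\mathcal O(D/n)$. Hence ample divisors are free. Working on covers, one sees that free divisors are nef, and that each of the three classes is closed under sums and positive rational multiples. Also, if $H$ is ample and $D$ is arbitrary, then $H+tD$ is ample for small $|t|$.

For a section $s$ of a line bundle, $X_s$ denotes the open set where $s$ generates.

**Definition.** Let $U\subset X$ be open. A class $\alpha\in H^i(U,\mathcal O(N))$ is *negligible* if, for every ample $H$ and every closed point $x\in X$, there is $c\in H^0(X,\mathcal O(H))$ such that $x\in X_c$ and $c\alpha=0$ in $H^i(U,\mathcal O(N+H))$.

By quasi-compactness, finitely many such $c$ then generate $\mathcal O(H)$. Theorem 2 therefore follows from the case $s=1$ of the next statement, applied to the ample divisor $H/n$.

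**Theorem 2.1.** *Let $N$ be nef, let $s$ be a section of a free divisor, and let $i>0$. Then every class in $H^i(X_s,\mathcal O(N))$ is negligible.*

## 3. First cohomology

Consider an extension $0\to N\to F\to\mathcal O\to0$ on a scheme, with $N$ a line bundle. Let $\rho:P(F)\to Y$ be the bundle of lines in $F$, and let $\Sigma=P(N)\subset P(F)$. The tautological subbundle of $\rho^*F$ is $\mathcal O(-\Sigma)$, and the composite $\mathcal O(-\Sigma)\to\rho^*F\to\mathcal O$ is the natural inclusion. We write line bundles additively and omit $\rho^*$.

### The split case

Geometrically, the next lemma produces a hypersurface with a large Seshadri constant at a point.

**Lemma 3.1.** *Let $n,m\ge1$. Let $N=\mathcal O(1)$ on $\mathbb P^n_{\mathbb Z}$, with coordinates $s_0,\dots,s_n$. There is an effective Cartier divisor $Z$ on $\mathbf P=P(N\oplus\mathcal O)$ such that:*

* *(a) $Z$ is ample, and $Z\sim a\Sigma+bN$ for integers $a,b$ with $a>0$;*
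* *(b) $(N-m\Sigma)|_Z$ is ample;*
* *(c) $\rho(Z\cap\Sigma)\subset\{s_n=0\}$ as sets.*

*Proof.* Put $e=m+2$. On a second copy of $\mathbb P^n_{\mathbb Z}$, with coordinates $u_0,\dots,u_n$, consider the forms
$$g_0=u_0^{e-1}u_1,\qquad g_j=u_0^{e-1}u_{j+1}+u_j^e\quad(1\le j<n),\qquad g_n=u_n^e .$$
At a common zero we get successively $u_n=0,\dots,u_1=0$. On the chart $u_0=1$, the $g_j$ generate the ideal $(u_1,\dots,u_n)$. So their zero scheme is the section $(1:0:\dots:0)$.

Let $V$ be the blow-up of this section. Let $\Theta$ be the pulled-back hyperplane class, and $E$ the exceptional divisor, with canonical section $\tau$. Since $\Theta$ and $\Theta-E$ embed $V$ in $\mathbb P^n\times\mathbb P^{n-1}$, their positive combinations are ample.

The sections $g_j/\tau$ generate the ample bundle $e\Theta-E$. They define a finite surjection $\psi:V\to\mathbb P^n_{\mathbb Z}$ with $\psi^*N=e\Theta-E$. As $e\ge2$, the section $g_n/\tau$ vanishes on $E$, so $\psi(E)\subset\{s_n=0\}$.

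The sections $u_0^e$ and $\tau$ have no common zero. They define a subbundle
$$(u_0^e,\tau):\mathcal O(-E)\to\psi^*N\oplus\mathcal O,$$
and hence a finite map $\iota:V\to\mathbf P$ lifting $\psi$, with $\iota^*\Sigma=E$. Let $Z$ be its reduced image. This is a prime divisor on the regular scheme $\mathbf P$, and (c) holds. Moreover
$$\iota^*(N-m\Sigma)=\Theta+(m+1)(\Theta-E)$$
is ample. Ampleness descends along finite surjections, which gives (b).

For (a), put $\xi=\Sigma+N$. This is the tautological quotient of $N\oplus\mathcal O$, so it is globally generated, $\rho$-ample, and trivial on $\Sigma$. Positive combinations of $\xi$ and $N$ are therefore ample. Write $Z\sim a\xi+b'N$. Then $a>0$, because $Z$ dominates $\mathbb P^n$. Over $\mathbb Q$, the set $Z\cap\Sigma$ is a nonempty proper subset of $\Sigma\cong\mathbb P^n$, so $b'>0$. ∎

### Deforming the split case

**Proposition 3.2.** *Let $N$ be an ample divisor on $X$, let $\alpha\in H^1(X,\mathcal O(N))$, let $x\in X$ be a closed point, and let $m\ge1$. There is $c\in H^0(X,\mathcal O(N/m))$ with $x\in X_c$ and $c\alpha=0$.*

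*Proof.* Replace $Y$ by a cover on which $N$ is defined, ample and globally generated, and to which $\alpha$ descends. Let $y\in Y$ be the image of $x$. It is a closed point, lying over a maximal ideal $\mathfrak m$ of $R$.

Cohomology commutes with localization on $R$, and elements of $R\setminus\mathfrak m$ are units at $x$. So we may assume that $R$ is local.

Choose generating sections $s_0,\dots,s_n$ of $N$, with $n\geq1$ and $s_n(y)\ne0$. They define a finite map $Y\to\mathbb P^n_R$.

**Step 1: the family.** On $Y\times_R\mathbb A^1_R$, with coordinate $\lambda$, take the extension
$$0\to N\to\mathcal F\to\mathcal O\to0$$
of class $\lambda\alpha$, and put $\mathcal P=P(\mathcal F)$. The subscheme $P_0=\{\lambda=0\}$ is a Cartier divisor on $\mathcal P$. It equals $Y\times_{\mathbb P^n_{\mathbb Z}}\mathbf P$, so it is finite over $\mathbf P_R$.

Let $L=a\Sigma+bN$ on $\mathcal P$, with $a,b$ from Lemma 3.1. Then $L|_{P_0}$ is ample. The equation of $Z$ pulls back to a section $w_0$ of $L|_{P_0}$. The bundle $N-m\Sigma$ is ample on the zero scheme of $w_0$, and this zero scheme contains no point of $\Sigma$ over $y$.

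**Step 2: lifting a power of $w_0$.** Let $o=(\mathfrak m,\lambda)\in\mathbb A^1_R$. By openness of ampleness, $L$ is ample over the local ring $R[\lambda]_o$. Serre vanishing gives $H^1(\mathcal P,kL)_o=0$ for some $k\geq1$. By the exact sequence
$$0\to kL\xrightarrow{\ \lambda\ }kL\to kL|_{P_0}\to0,$$
the section $w_0^k$ lifts over $R[\lambda]_o$. Clearing a denominator, we get $w\in H^0(\mathcal P,kL)$ whose restriction to $P_0$ is $w_0^k$ times a unit of $R$. Let $\mathcal W$ be the zero scheme of $w$. It is proper over $\mathbb A^1_R$.

**Step 3: making $\lambda$ a unit.** Let $\Omega\subset\mathbb A^1_R$ be the set of points over which

* $N-m\Sigma$ is ample on the fibre of $\mathcal W$, and
* the fibre of $\mathcal W\cap\Sigma$ has no point lying over $y$.

The first condition is open by openness of ampleness, and the second by properness. By Step 1, $o\in\Omega$. Hence $\Omega$ contains a closed point of $\mathbb A^1_{R/\mathfrak m}$ other than the origin. Lift its minimal polynomial to a monic $q\in R[\lambda]$.

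The ring $R'=R[\lambda]/(q)$ is local and finite free over $R$. The element $\lambda$ is a unit in $R'$, and $\operatorname{Spec}R'$ maps into $\Omega$.

Put $W=\mathcal W\times_{\mathbb A^1_R}\operatorname{Spec}R'$. Then $N-m\Sigma$ is ample on $W$. Since $L$ has positive degree on the fibres of the $\mathbb P^1$-bundle $\mathcal P_{R'}\to Y_{R'}$, the scheme $W$ meets every fibre. Since $N-m\Sigma$ has negative degree on these fibres, $W$ contains none of them. So $W\to Y$ is finite and surjective.

**Step 4: conclusion.** A reduced component of $W$ dominating $Y$ is a cover. This gives a $Y$-morphism $X\to W$, under which $x$ does not map into $\Sigma$. So $\Sigma$ pulls back to an effective divisor $D$ on $X$ such that $x\notin D$ and $N-mD$ is ample.

The pullback of $\mathcal F$ to $X$ is an extension of class $\lambda\alpha$, where $\lambda$ is now a unit. The tautological subbundle lifts the inclusion $\mathcal O(-D)\to\mathcal O$ to this extension. Therefore $\alpha$ maps to zero in
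$$\operatorname{Ext}^1(\mathcal O(-D),\mathcal O(N))=H^1(X,\mathcal O(N+D)).$$

The divisor $N/m-D$ is ample, hence free. Choose a section $c$ of it that generates at $x$. As a section of $\mathcal O(N/m)$ it still generates at $x$, since $x\notin D$. Multiplication by $c$ factors as
$$\mathcal O(N)\subset\mathcal O(N+D)\to\mathcal O(N+N/m).$$
Hence $c\alpha=0$. ∎

## 4. Proof of Theorem 2.1

**The case $i=1$.** First let $\alpha\in H^1(X,\mathcal O(N))$ with $N$ nef. Fix an ample $H$ and a closed point $x$.

The divisor $N'=N+H/2$ is ample. Choose $m$ such that $H/2-N'/m$ is ample. Choose sections $c'$ of $H/2$ and $c''$ of $H/2-N'/m$ that generate at $x$. Proposition 3.2 gives a section $c$ of $N'/m$ that generates at $x$ and kills $c'\alpha$. Then $cc'c''$ is a section of $H$ that generates at $x$ and kills $\alpha$. So $\alpha$ is negligible.

If $s$ is a section of a free divisor $L$, then
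$$H^1(X_s,\mathcal O(N))=\varinjlim_k H^1(X,\mathcal O(N+kL)),$$
with transition maps given by $s$. Each $N+kL$ is nef, so the case $i=1$ follows.

**The inductive step.** Let $i\ge2$, and assume the theorem for $i-1$. Call $s$ *good* if every class in $H^i(X_s,\mathcal O(N))$ is negligible for every nef $N$.

*Claim. Suppose that two sections $a,b$ generate a free divisor. If $sa$ and $sb$ are good, then $s$ is good.*

Fix $\alpha\in H^i(X_s,\mathcal O(N))$, an ample $H$, and a closed point $x$. Choose sections $c,c'$ of $H/3$, generating at $x$, that kill the restrictions of $\alpha$ to $X_{sa}$ and $X_{sb}$ respectively. By Mayer–Vietoris for $X_s=X_{sa}\cup X_{sb}$, the class $cc'\alpha$ is the boundary of some
$$\beta\in H^{i-1}(X_{sab},\mathcal O(N+2H/3)).$$
By induction, $\beta$ is killed by a section $c''$ of $H/3$ that generates at $x$. So $cc'c''\alpha=0$, which proves the claim.

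Now embed $Y$ in $\mathbb P^n_R$ with $n\geq 1$. Multiplication of $n$ binary linear forms is a finite surjection $(\mathbb P^1_R)^n\to\mathbb P^n_R$. A reduced component of the preimage of $Y$ that dominates $Y$ is a cover. We obtain an affine morphism $X\to(\mathbb P^1_R)^n$. Let $a_j,b_j$ be the pullbacks of the coordinates on the $j$-th factor.

For every choice of $z_j\in\{a_j,b_j\}$, the open set $X_{sz_1\cdots z_n}$ is affine, so $sz_1\cdots z_n$ is good. By the claim and descending induction on $j$, every $sz_1\cdots z_j$ is good. For $j=0$ this says that $s$ is good. This proves Theorems 2.1 and 2. ∎

## 5. Blow-ups and weak proregularity

We use the valuative criterion: for an ideal $J$ of a domain $A$, one has $f\in\overline J$ if and only if $f\in JV$ for every valuation ring $V$ between $A$ and its fraction field.

The $f$-null modules are closed under submodules, quotients and filtered colimits. They are also closed under extensions. To see this, let $\eta\in M$, where $M'\subset M$ and $M/M'$ are $f$-null. Choose $J=(c_1,\dots,c_l)$ with $J\eta\subset M'$ and $f\in\overline{J^{2n}}$. Choose finitely generated ideals $J_j$ killing $c_j\eta$, with $f\in\overline{J_j^{2ln}}$. Then $J'=JJ_1\cdots J_l$ kills $\eta$, and $f\in\overline{J'^{\,n}}$ by the valuative criterion.

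**Proposition 5.1.** *Let $S$ be a noetherian domain, let $Y$ be the blow-up of an ideal $\mathfrak b$, and let $0\ne f\in\mathfrak b$. Put $X=Y^+$. Then $H^0(X,\mathcal O)=S^+$, and the $S^+$-module $H^i(X,\mathcal O(N))$ is $f$-null for $i>0$ and $N$ nef.*

*Proof.* The ring of global functions on each cover is finite over $S$, and $X$ is normal with function field $\bar K$. This gives the first assertion.

Write $\mathfrak b\mathcal O_X=\mathcal O(-E)$. Then $E$ is effective and $-E$ is ample. By Theorem 2.1, a given class is killed by sections
$$c_1,\dots,c_l\in H^0(X,\mathcal O(-E/n))\subset S^+$$
that generate $\mathcal O(-E/n)$. So it is killed by the ideal $J=(c_1,\dots,c_l)$ of $S^+$, and $J^n\mathcal O_X=\mathfrak b\mathcal O_X$. Every valuation ring of $\bar K$ containing $S^+$ has a centre on $X$. Hence $f\in\overline{J^n}$. ∎

**Corollary 5.2.** *In this situation, let $K$ be a bounded complex of flat $S$-modules. If $\eta\in H^i(K)$ maps to zero in $H^i(K\otimes_S R\Gamma(Y,\mathcal O_Y))$, then its image in $H^i(K\otimes_S S^+)$ is $f$-null.*

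*Proof.* Let $Q$ be the cone of $S^+\to R\Gamma(X,\mathcal O_X)$. It has bounded, $f$-null cohomology, and hence so does $K\otimes_S Q$. The image of $\eta$ in $H^i(K\otimes_S S^+)$ dies in $H^i(K\otimes_S R\Gamma(X,\mathcal O_X))$. It therefore comes from $H^{i-1}(K\otimes_S Q)$. ∎

**Proof of Theorem 3.** A cycle, or an equation of integral dependence, involves only finitely many elements of $A$. Choose a finitely generated subring $S$ containing these elements and the $x_j$, with $f\in(\mathbf x)S$. Since $S^+\subset A$, we may assume $A=S^+$.

Apply Proposition 5.1 with $\mathfrak b=(\mathbf x)S$. We use the twisted Koszul complex familiar from proofs of the Briançon–Skoda theorem [LT]:
$$\mathcal K_i=\textstyle\bigwedge^i\mathcal O_X^r\otimes\mathcal O(-(r-i)E),\qquad0\le i\le r.$$
This is a subcomplex of the Koszul complex of $\mathbf x$ on $\mathcal O_X$. It is exact, because the $x_j$ generate $\mathcal O(-E)$. Its terms have $f$-null higher cohomology. By the hypercohomology spectral sequence, the complex $\Gamma(X,\mathcal K_\bullet)$ has $f$-null homology.

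For $i\geq1$ and $k\ge r$, the transition map $K_i(\mathbf x^k;A)\to K_i(\mathbf x;A)$ has entries in $I^{i(k-1)}\subset I^{r-i}$. So it sends cycles to cycles of $\Gamma(X,\mathcal K_\bullet)$, which proves part 1. Since $X$ is normal, $\overline{I^r}\subset\Gamma(X,\mathcal K_0)$, which proves part 2. ∎

**Example 5.3.** *The sequence $x,y,z$ is not weakly proregular in $\mathbb C[x,y,z]^+$.*

Let $S$ be a standard graded normal complex domain of dimension three that is not Cohen–Macaulay, such as [RSS, Example 2.4]. Choose a linear Noether normalization $P=\mathbb C[x,y,z]\subset S$. Choose the coordinates so that $S$ is étale over the generic points of $xyz=0$. Put
$$P_k=\mathbb C[x^{1/k},y^{1/k},z^{1/k}],\qquad S_k=S\otimes_PP_k.$$

The ring $S_k$ is finite free over $S$, so it satisfies Serre's condition $(S_2)$. At each prime of height at most one it is étale over $S$ or over $P_k$, so it is regular there. Being also connected and graded, $S_k$ is a normal domain. The normalized trace makes it a direct summand of $P^+$.

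The transition map
$$H_1(x,y,z;S_k)\to H_1(x^{1/k},y^{1/k},z^{1/k};S_k)$$
is the map $\operatorname{Tor}_1^P(S,P_k/(x,y,z))\to\operatorname{Tor}_1^P(S,\mathbb C)$. It is split surjective, and its target is nonzero because $S$ is not free over $P$. So the same transition map for $P^+$ is nonzero.

The isomorphism $P_k\cong P$ extends to an automorphism of $P^+$. Hence $H_1(x^k,y^k,z^k;P^+)\to H_1(x,y,z;P^+)$ is nonzero for every $k$.

## 6. Proof of Theorem 1

We recall a standard fact about depth.

**Lemma 6.1.** *Let $C$ be a complex with bounded cohomology over a noetherian ring, and let $I=(\mathbf x)$. Suppose that $H^j_{\mathfrak q}(C_{\mathfrak q})=0$ for all $j<h$ and all primes $\mathfrak q\supset I$. Then $H^j_I(C)=0=H^j(\mathbf x;C)$ for $j<h$.*

*Proof.* Let $j$ be minimal with $H^j_I(C)\neq0$, and let $\mathfrak q$ be an associated prime of this module. Then $\mathfrak q\supset I$ and
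$$H^j_{\mathfrak q}(C_{\mathfrak q})=H^0_{\mathfrak q}\big(H^j_I(C)_{\mathfrak q}\big)\ne0.$$
So $j\ge h$. The Koszul statement follows because $C$ and $R\Gamma_I(C)$ have the same Koszul cohomology. ∎

Let $K$ be either the Čech complex or the cohomological Koszul complex of $\mathbf x$ over $R$. Let $\eta\in H^i(K\otimes R^+)$ with $i<h$. It comes from a class $\eta_S\in H^i(K\otimes S)$, for some normal ring $S\subset R^+$ that is finite over $R$. By the dimension formula, every prime of $S$ containing $I$ has height at least $h$.

**The case $\mathbb Q\subset R$.** Choose a resolution $Y\to\operatorname{Spec}S$ that is the blow-up of a nonzero ideal $\mathfrak b$. Put $C=R\Gamma(Y,\mathcal O_Y)$.

Let $\mathfrak q$ be a prime of $S$. By excellence, the base change $\hat Y$ of $Y$ to $\widehat{S_{\mathfrak q}}$ is a resolution of this complete normal domain. By local and Grothendieck duality, $H^j_{\mathfrak q}(C_{\mathfrak q})$ is the Matlis dual of $H^{\operatorname{ht}\mathfrak q-j}(\hat Y,\omega_{\hat Y})$. The vanishing theorem gives
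$$H^j_{\mathfrak q}(C_{\mathfrak q})=0\quad\text{for }j\neq\operatorname{ht}\mathfrak q.\tag{2}$$

By Lemma 6.1, $H^i(K\otimes C)=0$. By Corollary 5.2, $\eta$ is $f$-null for any nonzero $f\in\mathfrak b\cap R$. Such an $f$ exists because $S$ is integral over $R$.

**The remaining cases.** If $R$ has characteristic $p$, then every $(R^+)_{\mathfrak q}$ is a big Cohen–Macaulay $R_{\mathfrak q}$-module [HH2]. So $\eta=0$ by Lemma 6.1.

Finally, suppose $\mathbb Z\subset R$. Choose $\mathfrak b\subset S$ whose blow-up is a resolution after tensoring with $\mathbb Q$. The argument above gives $H^i(K\otimes C)\otimes\mathbb Q=0$. Hence $l\eta$ is $f$-null for some integer $l\ne0$.

For each prime number $p$, the module $R^+/p$ is Cohen–Macaulay at every prime of $R/p$ [Bh, Theorem 1.1]. By Lemma 6.1, $H^{i-1}(K\otimes R^+/p)=0$. So $H^i(K\otimes R^+)$ has no $\mathbb Z$-torsion, and $\eta$ has the same annihilator as $l\eta$. ∎

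## 7. Proof of Theorem 4

The passage from almost vanishing to vanishing through a localized product is a device due to Gabber. Let $\mathcal S$ be the multiplicative set defining $B$. The functor
$$M\mapsto\mathcal S^{-1}\prod_{\mathbb N}M$$
on $R^+$-modules is exact. It kills every $v$-almost zero module: given $(\eta_n)$, choose $c_n$ killing $\eta_n$ with $v(c_n)<1/n$.

**Part 1.** By Theorem 1 and (1), each member of a system of parameters is a nonzerodivisor on $B$ modulo the preceding ones.

Finitely many elements of $R^+$ of positive value generate a proper ideal of $B$. Otherwise some $(c_n)\in\mathcal S$ would have all $v(c_n)$ bounded below by a positive constant. In particular $\mathfrak mB\ne B$, so $B$ is a balanced big Cohen–Macaulay algebra.

Up to units, a sequence $\mathbf y$ of length $r$ in $B$ comes from sequences $\mathbf y_n$ in $R^+$. Then
$$H_i(\mathbf y^l;B)=\mathcal S^{-1}\prod_nH_i(\mathbf y_n^l;R^+).$$
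For $i>0$, consider the transition map from exponent $(r+1)l$ to exponent $l$. In each factor its image is $v$-almost zero by Theorem 3; when $\mathbf y_n=0$, the map is zero. So the transition map for $B$ is zero.

**Part 2.** If $R$ is regular, the Tor modules vanish for $i>\dim R$.

Conversely, suppose they are almost zero for $i\gg0$. Since $k$ has a resolution by finite free modules,
$$\operatorname{Tor}_i^R(k,B)=\mathcal S^{-1}\prod_{\mathbb N}\operatorname{Tor}_i^R(k,R^+)=0\quad\text{for }i\gg0.$$

We may assume $d=\dim R\geq1$. Choose a system of parameters $x_1,\dots,x_d$ and compatible roots of its members. Put
$$I_n=(x_1^{1/n!},\dots,x_d^{1/n!})R^+,\qquad J=\bigcup_nI_nB.$$
The ideal $J$ has three properties.

* *$J\ne B$.* This was shown in part 1.
* *$B/J$ has flat dimension at most $d$ over $B$.* By Theorem 1, applied to a finite extension of $R$, each $I_nB$ is generated by a regular sequence of length $d$.
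* *$\mathfrak mB\subset J$.* If $z\in\mathfrak m$, then $z^l\in(\mathbf x)$ for some $l$. So $z\in\overline{I_n^d}$ once $n!\ge ld$. Theorem 3(2) then gives $z\in I_nB$.

We conclude as in [BIM, Theorem 2.1]. The complex
$$k\otimes_R^LB/J\simeq(k\otimes^L_RB)\otimes_B^LB/J$$
has bounded homology. As an $R$-module, $B/J$ is a nonzero direct sum of copies of $k$. So $\operatorname{Tor}_i^R(k,k)=0$ for $i\gg0$, and $R$ is regular.

**Part 3.** Every normal ring $S\subset R^+$ that is finite over $R$ is a direct summand of $R^+$, by the normalized trace. So $\operatorname{Tor}_i^R(k,S)=0$, which means $\operatorname{pd}_RS<i$. Since $R^+$ is the filtered union of these rings, $\operatorname{Tor}_j^R(k,R^+)=0$ for all $j\ge i$. Now apply part 2. ∎

## 8. Proof of Theorem 5

Part 1 follows from Theorem 1, via (1), and from Theorem 3(2).

For the other parts we may assume $d\ge1$. The complex $C=R\Gamma(Y,\mathcal O_Y)$ does not depend on the resolution. Choose $Y$ to be a blow-up whose reduced closed fibre is a simple normal crossings divisor $\sum E_j$.

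**Proposition 8.1.** *If $\eta\in H^d_{\mathfrak m}(R)$ becomes $v$-almost zero in $H^d_{\mathfrak m}(R^+)$, then $\eta$ maps to zero in $H^d_{\mathfrak m}(C)$.*

*Proof.* Both maps factor through the local cohomology of the normalization, so we may assume that $R$ is normal.

**Step 1.** *There is a constant $\kappa>0$ with $\operatorname{ord}_y(a)\le\kappa\, v(a)$ for all $0\ne a\in R$ and all $y\in Y$.*

Since $v(a)\ge v(\mathfrak m)\operatorname{ord}_{\mathfrak m}(a)$, it suffices to bound $\operatorname{ord}_y(a)$ by a constant multiple of $\operatorname{ord}_{\mathfrak m}(a)$.

Write $\operatorname{div}(a)=\sum\nu_jE_j+D$, where $D$ is effective and contains no $E_j$. Rees's form of Izumi's theorem [Re] says that, on a complete local domain, each divisorial valuation centred at $\mathfrak m$ is bounded by a constant multiple of $\operatorname{ord}_{\mathfrak m}$. This bounds the $\nu_j$.

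The effective divisor $D|_{E_j}$ is linearly equivalent to $-\sum_l\nu_lE_l|_{E_j}$. So its degree in a fixed projective embedding of $E_j$ satisfies a bound of the same kind. This degree bounds its multiplicity at any closed point $y\in E_j$, and hence bounds $\operatorname{ord}_yD$.

This proves the inequality at closed points of $Y$. It follows at all points by upper semicontinuity of the order.

**Step 2.** Fix $\varepsilon>0$ with $d\kappa\varepsilon<1$. Choose $c$ with $v(c)<\varepsilon$ that kills the image of $\eta$. The relation $c\eta=0$ holds in $H^d_{\mathfrak m}(S)$, where $S$ is the normalization of $R$ in a suitable finite Galois extension. Let $G$ be the Galois group and $n=|G|$. The ring $S$ is complete local, and the annihilator $J\subset S$ of the image of $\eta$ is $G$-stable.

A general $\mathbb Q$-linear combination $c'$ of the conjugates of $c$ satisfies $v(gc')\le v(c)$ for all $g\in G$. Indeed, each of these conditions fails only on a proper subspace. Hence $a=\prod_g gc'$ is a nonzero element of $R\cap J^n$ with $v(a)<n\varepsilon$.

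**Step 3.** Choose a projective resolution $Y'$ of $S$ with a morphism $\pi:Y'\to Y$, such that $J\mathcal O_{Y'}=\mathcal O(-F)$ is invertible. Let $K_\pi$ be the ramification divisor, so that $\omega_{Y'}=\pi^*\omega_Y(K_\pi)$. We claim that $K_\pi\ge dF$.

Let $\Gamma$ be a prime divisor on $Y'$. Its valuation restricts to $e\cdot w$, where $w$ is a divisorial valuation over $Y$ and $e$ is the ramification index. Let $y$ be the centre of $w$ on $Y$, and $A_Y(w)$ its log discrepancy. Ramification is tame, so
$$\operatorname{ord}_\Gamma K_\pi+1=eA_Y(w).$$
On a regular excellent $\mathbb Q$-scheme one has $w(a)\le A_Y(w)\operatorname{ord}_y(a)$ [JM, Proposition 5.10]. Therefore
$$d\operatorname{ord}_\Gamma F\le\tfrac dn\operatorname{ord}_\Gamma(a)\le d\kappa\varepsilon\,(\operatorname{ord}_\Gamma K_\pi+1)<\operatorname{ord}_\Gamma K_\pi+1 .$$
The two ends are integers, so the claim follows.

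**Step 4.** The ideal $J$ has a reduction with $d$ generators, and these generate $\mathcal O(-F)$. Their Koszul complex, twisted by $\omega_{Y'}(-dF)$, is exact. Its terms are sums of sheaves $\omega_{Y'}(-jF)$ with $0\le j\le d$, which have no higher cohomology by the vanishing theorem. We obtain Skoda's inclusion
$$H^0(Y',\omega_{Y'}(-dF))\subset J\omega_S .$$

Let $\theta\in H^0(Y,\omega_Y)$. By Step 3, $\pi^*\theta\in J\omega_S$, and its trace is $n\theta$. Under local duality, the trace $\omega_S\to\omega_R$ is dual to $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(S)$. As $J$ kills the image of $\eta$,
$$n\langle\eta,\theta\rangle_R=\langle\eta,\pi^*\theta\rangle_S=0.$$
The map $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(C)$ is dual to the inclusion $H^0(Y,\omega_Y)\subset\omega_R$. So it kills $\eta$. ∎

**Part 2.** The kernel is contained in $(\mathbf x)^\dagger$ by Corollary 5.2.

Conversely, let $z\in(\mathbf x)^\dagger$. By Proposition 8.1, the class $[z/(x_1\cdots x_d)]$ dies in $H^d_{\mathfrak m}(C)$. By (2), applied to the normalization, $R\Gamma_{\mathfrak m}(C)$ is concentrated in degree $d$. So $H_0(\mathbf x;C)=H^d(\mathbf x;C)$ injects into $H^d_{\mathfrak m}(C)$. Hence $z$ lies in the kernel.

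**Part 3.** If $R$ has rational singularities, then $R\simeq C$, and part 2 gives $(\mathbf x)^\dagger=(\mathbf x)$.

Conversely, suppose this equality holds for all systems of parameters. By part 1,
$$(x_1,\dots,x_{i-1}):x_i\ \subset\ \bigcap_l(x_1,\dots,x_{i-1},x_i^l,\dots,x_d^l)=(x_1,\dots,x_{i-1}).$$
So $R$ is Cohen–Macaulay. The map $H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}(C)$ is injective by part 2, applied to all $\mathbf x^l$. It is surjective because it is dual to an inclusion. The cone of $R\to C$ thus has bounded, finitely generated cohomology and no local cohomology. Hence it is zero. ∎

## 9. Proof of Theorem 6

Let $Y=\operatorname{Proj}R$ and $X=Y^+$. Choose $e$ such that $R_e$ generates the $e$-th Veronese subring, and choose $0\ne u\in R_e$. Put $H=\frac1e\operatorname{div}(u)$ and $T=u^{1/e}$, and define
$$G=\bigoplus_{t\in\mathbb Q}H^0(X,\mathcal O(tH))\,T^t .$$
This graded domain contains $R$. A power of each homogeneous element lies in the section ring of $\mathcal O(e)$ on a cover, which is finite over the Veronese subring. Hence $G\subset R^{+\mathrm{GR}}$.

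The Čech complex gives $H^0_{\mathfrak m}(G)=H^1_{\mathfrak m}(G)=0$ and
$$H^{i+1}_{\mathfrak m}(G)_t=H^i(X,\mathcal O(tH))\qquad(i\ge1).$$

Call a homogeneous element of a graded $G$-module *small* if it is killed by nonzero homogeneous elements of arbitrarily small degree. Modules whose homogeneous elements are all small are closed under graded subquotients and extensions. It suffices to show that $\alpha\in H^i(X,\mathcal O(tH))$, with $i\geq1$, is small whenever $t\ge0$ or $i<\dim Y$. For $t\ge0$ this is Theorem 2.1.

Suppose $t<0$ and $i<\dim Y$. Descend $\alpha$ to a cover $Y'$ on which $-tH$ is an ample Cartier divisor. Let $Y_1\to Y'$ be a resolution obtained by blowing up an ideal, which pulls back to $\mathcal O(-E)$. Let $g:X_1=Y_1^+\to X$ be the induced map. By Kawamata–Viehweg vanishing on $Y_1$, we have $g^*\alpha=0$. By Proposition 5.1, $g_*\mathcal O_{X_1}=\mathcal O_X$.

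By the Leray spectral sequence, it is enough to prove that classes in $H^p(X,R^qg_*\mathcal O(t'H))$ are small for $q>0$ and all $t'$. Compute these groups with the Čech complex of a finite covering by affine opens $X_a$, with $a\in R_e$. It remains to treat classes in $H^q((X_1)_s,\mathcal O(t'H))$, where $s$ is a product of such elements $a$. Multiplying by a power of $s$, we may assume $t'\geq0$.

For small rational $\delta>0$, the divisor $H-\delta E$ is ample on $X_1$. By Theorem 2.1 on $X_1$, for each rational $\varepsilon>0$ the class is killed by a nonzero section of
$$\mathcal O(\varepsilon H-\varepsilon\delta E)\subset\mathcal O(\varepsilon H).$$
Since $g_*\mathcal O_{X_1}=\mathcal O_X$, this section is an element of $G$ of degree $\varepsilon$. ∎
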